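\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Multi-bubble solutions for the critical wave equation in 3D]{Multi-bubble solutions for the energy-critical wave equation in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $u_{tt}=\Delta u+u^5$ in $\R^3$. Given any $k\ge2$ distinct points, we construct a solution which, as $t\to\infty$, concentrates one bubble at each of them and emits no radiation. The scales decay like $e^{-2\kappa t}$, where $\kappa$ is a value at which a matrix built from the Green function of $-\Delta+\kappa^2$ is singular. Bubbles of both signs are allowed. We also show that this condition is necessary for nondegenerate configurations of bubbles with comparable scales.
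\end{abstract}

\maketitle

\section{Introduction}

Let us consider the focusing energy-critical wave equation
\begin{equation}\label{W}
u_{tt}=\Delta u+|u|^{\frac4{N-2}}u\quad\text{in }\R^N
\end{equation}
in dimension $N=3$. We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and the pairing of $L^2(\R^3)$. Solutions satisfy $(u,u_t)\in C(I;\dot H^1\times L^2)$ and $u\in L^5_{loc}(I;L^{10})$, and they conserve the energy
\[
E(u,u_t)=\tfrac12\|u_t\|^2+J(u),\qquad J(u)=\frac12\int_{\R^3}|\nabla u|^2-\frac16\int_{\R^3}u^6 .
\]
The positive stationary solutions are the bubbles
\[
U_{\mu,\xi}(x)=\mu^{-1/2}U\Bigl(\frac{x-\xi}\mu\Bigr),\qquad U(y)=\frac{\alpha_3}{(1+|y|^2)^{1/2}},\qquad\alpha_3=3^{1/4}.
\]

This paper deals with solutions which, for large times, consist only of bubbles shrinking at different points. Let $k\ge2$, let $\zeta=(\zeta_1,\dots,\zeta_k)$ be distinct points of $\R^3$ and let $\iota_j\in\{-1,1\}$. A solution on an interval $[T_0,\infty)$ is a \emph{pure $k$-bubble at $\zeta$ with signs $\iota$} if there are continuous functions $\mu_j(t)\to0^+$ and $\xi_j(t)\to\zeta_j$ such that
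\begin{equation}\label{pure}
\Bigl\|\nabla\Bigl(u(t)-\sum_{j=1}^k\iota_jU_{\mu_j(t),\xi_j(t)}\Bigr)\Bigr\|+\|u_t(t)\|\to0\quad\text{as }t\to\infty .
\end{equation}

Bounded solutions of \eqref{W} split into decoupled solitons and radiation. This was proved by Duyckaerts, Kenig and Merle \cite{DKM} for radial solutions in $\R^3$, and by Duyckaerts, Jia, Kenig and Merle \cite{DJKM} without symmetry, along a sequence of times. These theorems do not say which collections of solitons occur.

In higher dimensions several examples are known. Jendrej \cite{J} found radial two-bubbles for $N=6$, and Martel and Merle \cite{MM} found travelling multi-solitons for $N=5$. The closest result to ours is due to Jendrej and Martel \cite{JM}. For $N=5$ they constructed pure $k$-bubbles with positive signs at arbitrary points, with $\mu_j\sim c_jt^{-2}$.

When $N=3$, a single bubble coupled to radiation can concentrate at a power rate, in finite time (Krieger, Schlag and Tataru \cite{KST}) or in infinite time (Donninger and Krieger \cite{DK}). Kadar \cite{Ka} constructed solutions made of solitons that travel apart. Shen \cite{Sh} showed that radial solutions carry at most one bubble. We are not aware of any example of a pure $k$-bubble in dimension three. One obstacle is that the scaling mode $\partial_\mu U_{\mu,\xi}$ is not in $L^2(\R^3)$, so the scales do not obey a closed system of ordinary differential equations as they do in \cite{JM}.

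We take the missing law from an elliptic problem. Musso and Salazar \cite{MS}, extending the one-bubble result of \cite{DDM}, built multispike solutions of $\Delta u+\lambda u+u^5=0$ in three-dimensional domains. Their solutions appear at values of $\lambda$ where the matrix formed by the Robin and Green functions of $-\Delta-\lambda$ is singular, and the heights of the spikes are read off from its Perron--Frobenius null vector. We use the same matrix in $\R^3$, with $\lambda=-\kappa^2$. Here $\kappa$ is not a parameter of the equation but the unknown rate of concentration. For one bubble of the critical heat equation, a zero of the Robin function selects the rate in a similar way, see Ageno and del Pino \cite{AdP}.

For $\kappa\ge0$ let
\[
G_\kappa(x)=\frac{e^{-\kappa|x|}}{4\pi|x|},\qquad\Gamma=G_0,
\]
and let $M_\kappa=M_\kappa(\zeta)$ be the $k\times k$ matrix with entries
\[
(M_\kappa)_{ij}=\begin{cases}\dfrac\kappa{4\pi}&\text{if }i=j,\\[1ex]-G_\kappa(\zeta_i-\zeta_j)&\text{if }i\ne j.\end{cases}
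\]
The following is the main theorem of the paper.

\begin{theorem}\label{thm1}
Assume that $\kappa>0$ and $v\in\R^k$ satisfy
\begin{itemize}
\item[(i)] $M_\kappa(\zeta)v=0$,
\item[(ii)] $v_j\neq0$ for $j=1,\dots,k$.
\end{itemize}
Then \eqref{W} has a pure $k$-bubble at $\zeta$ with signs $\iota_j=\operatorname{sign}v_j$ such that, for some $\theta>0$,
\[
\mu_j(t)=\Bigl(\frac{v_j}{4\pi\alpha_3}\Bigr)^2e^{-2\kappa t}\bigl(1+O(e^{-\theta\kappa t})\bigr),\qquad\xi_j(t)=\zeta_j+O(e^{-\kappa t}).
\]
The left-hand side of \eqref{pure} is $O(e^{-\kappa t})$, and $E(u,u_t)=kJ(U)$.
\end{theorem}

The hypotheses can be met for every configuration.

\begin{corollary}\label{cor}
For any $k\ge2$ distinct points of $\R^3$ there is a pure $k$-bubble at these points with all signs positive. Its scales decay like $e^{-2\kappa t}$, where $\kappa>0$ is the only zero of the least eigenvalue of $M_\kappa(\zeta)$.
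\end{corollary}

Thus the concentration is exponential, in contrast with dimension five, and its exponent depends on the positions of the points. The next result is a converse.

\begin{theorem}\label{thm2}
Assume that $\det M_0(\zeta)\ne0$. Let $u$ be a pure $k$-bubble at $\zeta$ with signs $\iota$, such that the quotients $\mu_i(t)/\mu_j(t)$ are bounded. Then there are $\kappa>0$ and $v\in\ker M_\kappa(\zeta)$ with $\iota_jv_j>0$ for all $j$, and
\[
\lim_{t\to\infty}\frac{\log\mu_j(t)}t=-2\kappa,\qquad j=1,\dots,k .
\]
\end{theorem}

For example, two bubbles of comparable scales at distance $R$ must have the same sign, and their exponent solves $\kappa Re^{\kappa R}=1$. Four bubbles at the vertices of a long rectangle may have mixed signs. We do not treat necessity for incomparable scales or singular $M_0$, nor uniqueness.

Let us explain the role of $M_\kappa$. Outside its core, a bubble looks like a point charge $m_j\Gamma(x-\zeta_j)$ with $|m_j|=4\pi\alpha_3\mu_j^{1/2}$. Solvability in the core requires the regular part of $u$ to vanish at $\zeta_j$. The function $e^{-\kappa t}\sum_jv_jG_\kappa(x-\zeta_j)$ solves the free wave equation away from the points, and its regular part at $\zeta_j$ is $-e^{-\kappa t}(M_\kappa v)_j$. So (i) says that it is a decaying mode for a Laplacian with point interactions, in the sense of \cite{AGHH,Te}.

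As in \cite{J,JM}, we solve backwards from a large time and select the final data by a topological argument. The main error terms are quadratic in the part of the solution that lies in the cores, and they have borderline size. In those papers such terms are handled with a virial correction. We show instead that their time averages are small, by applying the RAGE theorem on the fast time scale $\mu_j$. Conservation of energy then closes the estimates.

Section~\ref{sEnergy} contains the expansion of the energy and the study of its quadratic part. The linearized wave equation around one bubble is treated in Section~\ref{sLinear}, and the result is transferred to \eqref{W} in Section~\ref{sNonlinear}. Section~\ref{sReduced} derives the reduced system. Theorems~\ref{thm1} and \ref{thm2} are proved in Sections~\ref{sProof} and \ref{sNec}. Section~\ref{sEx} contains Corollary~\ref{cor} and the examples.

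\section{Energy expansion of a multi-bubble approximation}\label{sEnergy}

Let $\cL=-\Delta-5U^4$ and
\[
Z_0=\partial_\mu U_{\mu,0}\big|_{\mu=1}=\frac{\alpha_3}2\frac{|y|^2-1}{(1+|y|^2)^{3/2}},\qquad Z_a=\partial_aU\quad(a=1,2,3),\qquad\Theta_a=U^4Z_a .
\]
The matrix $\la Z_a,\Theta_b\ra$, $0\le a,b\le3$, is diagonal and invertible, and $\la Z_a,U^5\ra=0$. We use the following known facts \cite{Rey,DM}. The kernel of $\cL$ in $\dot H^1$ is spanned by $Z_0,\dots,Z_3$. The operator $\cL$ has exactly one negative eigenvalue $-\nu^2$. It is simple, and its eigenfunction $Y$, with $\|Y\|=1$, decays exponentially together with its derivatives. For some $c\in(0,1)$,
\begin{equation}\label{coer}
\la\cL\phi,\phi\ra\ge c\|\nabla\phi\|^2\quad\text{if }\phi\in\dot H^1,\ \la\phi,Y\ra=\la\phi,\Theta_a\ra=0\text{ for }a=0,\dots,3 .
\end{equation}
Moreover, $\cL$ has no positive eigenvalues, by Kato's theorem \cite[Theorem XIII.58]{RS}.

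The points and the signs are fixed from now on. Let $B_j$ be the ball with center $\zeta_j$ and radius $\frac14\min_{i\ne l}|\zeta_i-\zeta_l|$. For small $\mu_j$, for $\xi_j$ near $\zeta_j$ and for a function $\Phi$, we set
\[
U_j=U_{\mu_j,\xi_j},\qquad m_j=\iota_j\int U_j^5=4\pi\alpha_3\iota_j\mu_j^{1/2},\qquad\Phi_{[j]}(x)=\mu_j^{-3/2}\Phi\Bigl(\frac{x-\xi_j}{\mu_j}\Bigr).
\]
If $|\Phi|\le CU^5$, then
\begin{equation}\label{pair}
\mu_j^{-1}|\la g,\Phi_{[j]}\ra|\le C\int U_j^5|g|\le C\min\{\|\nabla g\|,|m|\,\|g\|_\infty\}.
\end{equation}
Also $\int U_j^5U_i\le C|m|^2$ for $i\ne j$.

Suppose that $u$ is close in $\dot H^1$ to a sum $\sum\iota_jU_{\tilde\mu_j,\tilde\xi_j}$ of this kind. We rescale around each bubble and apply the implicit function theorem. This gives unique nearby parameters such that
\begin{equation}\label{orth}
\la u-\iota_jU_j,(\Theta_a)_{[j]}\ra=0,\qquad j=1,\dots,k,\quad a=0,\dots,3 .
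\end{equation}
They satisfy
\begin{equation}\label{near}
\frac{|\mu_j-\tilde\mu_j|+|\xi_j-\tilde\xi_j|}{\tilde\mu_j}\le C\int U_{\tilde\mu_j,\tilde\xi_j}^5\,|u-\iota_jU_{\tilde\mu_j,\tilde\xi_j}| .
\end{equation}
Along a solution of \eqref{W} they are $C^1$ functions of $t$. We write
\[
V=\sum_j\iota_jU_j,\qquad w=u-V,\qquad d=\|\nabla w\|+\|u_t\|+|m|,\qquad\omega=d+|\xi-\zeta| .
\]
We say that $u$ is \emph{in the multi-bubble regime} on an interval if, on that interval, \eqref{orth} holds, $|m_j|\ge c_0|m|$ for all $j$ and a fixed $c_0>0$, and $\omega$ is sufficiently small. In particular $\mu_j$ is then comparable to $|m|^2$. Constants may depend on $\zeta$ and $c_0$, but not on the solution or on the interval.

In this regime $\int U_j^5|u-\iota_jU_j|\le Cd$. Since $\partial_tU_j=\mu_j'(Z_0)_{[j]}-\xi_j'\cdot(\nabla U)_{[j]}$, differentiation of \eqref{orth} gives
\begin{equation}\label{mod}
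|\mu_j'|+|\xi_j'|\le C\sum_a|\la u_t,(\Theta_a)_{[j]}\ra|\le Cd .
\end{equation}

We identify a pair $f=(h,n)\in\mathcal X:=\dot H^1\times\R^k$ with the function $h+\sum_jn_j\Gamma(\cdot-\zeta_j)$. This identification is injective. By scaling, $\|\iota_jU_j-m_j\Gamma(\cdot-\xi_j)\|=C\mu_j$ and $\|\Gamma(\cdot-\xi_j)-\Gamma(\cdot-\zeta_j)\|=C|\xi_j-\zeta_j|^{1/2}$. Hence
\begin{equation}\label{L2}
\|u-(w,m)\|\le Cd\,\omega^{1/2}.
\end{equation}
On $\mathcal X$ we define the quadratic forms
\[
Q(f)=\|\nabla h\|^2+n\cdot M_0n,\qquad Q_{\mu,\xi}(f)=Q(f)-5\sum_j\int U_j^4h^2 .
\]

\begin{lemma}\label{lemE}
In the multi-bubble regime,
\[
2\bigl(E(u,u_t)-kJ(U)\bigr)=\|u_t\|^2+Q_{\mu,\xi}(w,m)+O(d^2\omega).
\]
\end{lemma}

\begin{proof}
In $B_j$ we have $V=\iota_jU_j+S_j$, where $\|S_j\|_{C^1(B_j)}\le C|m|$ and $S_j(\xi_j)=-(M_0m)_j+O(|m|\omega)$. Outside the balls, $U_j\le C|m|(1+|x|)^{-1}$. Since $\int U_j^5|x-\xi_j|=C\mu_j^{3/2}$ and $\int U_j^4=C\mu_j$, we obtain
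\begin{align*}
\|\nabla V\|^2=\sum_j\int\iota_jU_j^5V&=k\int U^6+\sum_jm_jS_j(\xi_j)+O(|m|^4),\\
\int V^6&=k\int U^6+6\sum_jm_jS_j(\xi_j)+O(|m|^4).
\end{align*}
Thus $J(V)=kJ(U)+\frac12m\cdot M_0m+O(|m|^2\omega)$. The norms $\|U_j^4\|_{L^{6/5}}$ and $\|U_j^3\|_{L^{3/2}}$ are multiples of $\mu_j^{1/2}$, so the same splitting gives
\[
\Bigl\|V^5-\sum_j\iota_jU_j^5\Bigr\|_{L^{6/5}}+\Bigl\|V^4-\sum_jU_j^4\Bigr\|_{L^{3/2}}\le C|m|^2 .
\]
The lemma follows from Taylor's formula for $J(V+w)$, whose cubic remainder is $O(d^3)$.
\end{proof}

We turn to the sign of $Q$, which is the quadratic form of a Laplacian with point interactions \cite{Te}. For $\kappa>0$ the matrix $4\pi\partial_\kappa M_\kappa=(e^{-\kappa|\zeta_i-\zeta_j|})$ is positive definite, because $e^{-\kappa|x|}$ has a positive Fourier transform. So the ordered eigenvalues of $M_\kappa$ are strictly increasing in $\kappa$, and they are positive for large $\kappa$. Let $p$ be the number of negative eigenvalues of $M_0$. Then there are exactly $p$ values $\kappa_1\ge\dots\ge\kappa_p>0$ at which $M_\kappa$ is singular, each repeated according to the dimension of the kernel.

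To $\kappa>0$ and $v\in\ker M_\kappa$ we associate
\begin{equation}\label{F}
F=\sum_jv_jG_\kappa(\cdot-\zeta_j)=(P,v)\in\mathcal X,\qquad P=\sum_jv_j(G_\kappa-\Gamma)(\cdot-\zeta_j).
\end{equation}
The function $P\in\dot H^1$ is bounded and Lipschitz, and
\begin{equation}\label{P}
\Delta P=\kappa^2F,\qquad P(\zeta_j)=(M_0v-M_\kappa v)_j=(M_0v)_j .
\end{equation}

\begin{lemma}\label{lemQ}
For $F$ as in \eqref{F} and all $f\in\mathcal X$ we have $Q(F,f)=-\kappa^2\la F,f\ra$. There are functions $F_l=(P_l,v^l)$ of this form, associated with $\kappa_l$ for $l=1,\dots,p$, which are orthonormal in $L^2$. If $\la f,F_l\ra=0$ for all $l$, then $Q(f)\ge0$. If moreover $Q(f)=0$ and $\det M_0\ne0$, then $f=0$.
\end{lemma}

\begin{proof}
Let $f=(h,n)$. By \eqref{P} and the identity $P=-\kappa^2\Gamma*F$,
\[
Q(F,f)=-\kappa^2\la F,h\ra+\sum_jn_jP(\zeta_j)=-\kappa^2\la F,f\ra .
\]
Hence functions associated with different values of $\kappa$ are orthogonal, and the $F_l$ are obtained by orthonormalizing within each kernel.

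The form $Q$ is nonnegative on a subspace of codimension $p$, and it is negative definite on the span of the $F_l$. It is therefore nonnegative on the $Q$-orthogonal complement of that span, which is the set where all $\la f,F_l\ra$ vanish. If $Q(f)=0$ for such an $f$, the Cauchy--Schwarz inequality shows that $Q(f,\cdot)$ vanishes on this complement, and hence on $\mathcal X$. So $h=0$ and $M_0n=0$.
\end{proof}

The next lemma compares $Q_{\mu,\xi}$ with $Q$.

\begin{lemma}\label{lemC}
Consider a sequence of parameters with $\mu\to0$ and $\xi\to\zeta$, and a sequence $f=(h,n)$ converging weakly in $\mathcal X$ to $f_\infty=(h_\infty,n_\infty)$. Assume that $\mu_j^{-1}\la h,\Phi_{[j]}\ra\to0$ for all $j$ and all $\Phi\in\{Y,\Theta_0,\dots,\Theta_3\}$. Then
\[
Q_{\mu,\xi}(f)\ge Q(f_\infty)+c\|\nabla(h-h_\infty)\|^2+o(1).
\]
\end{lemma}

\begin{proof}
Let $r=h-h_\infty$. It suffices to argue along a subsequence on which $\mu_j^{1/2}r(\xi_j+\mu_j\,\cdot)\rightharpoonup\phi_j$ in $\dot H^1$ for each $j$. The same rescalings of the fixed function $h_\infty$ tend weakly to zero. Hence $\phi_j$ satisfies the conditions in \eqref{coer}, and $\int U_j^4h^2\to\int U^4\phi_j^2$. As the balls $B_j$ are disjoint, $\sum_j\|\nabla\phi_j\|^2\le\|\nabla r\|^2+o(1)$. By \eqref{coer},
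\[
5\sum_j\int U_j^4h^2\le(1-c)\|\nabla r\|^2+o(1).
\]
It remains to note that $Q(f)=Q(f_\infty)+\|\nabla r\|^2+o(1)$.
\end{proof}

\section{The linear problem}\label{sLinear}

In this section we consider the equation
\begin{equation}\label{lin}
\phi_{ss}+\cL\phi=0 .
\end{equation}
Multiplication by $U^4$ maps $\dot H^1$ into $L^2$. So \eqref{lin} is well posed in $\dot H^1\times L^2$, weak solutions bounded in this space are unique, and $\|\phi_s\|^2+\la\cL\phi,\phi\ra$ is conserved.

Let $\Pi$ be the projection of $\dot H^1$, along the span of the $Z_a$, onto $\{\phi:\la\phi,\Theta_a\ra=0,\ a=0,\dots,3\}$. Let
\[
\mathcal T=\{Z_0+y\cdot\nabla Z_0,\ \partial_1Z_0,\ \partial_2Z_0,\ \partial_3Z_0\}.
\]
These four functions are $O((1+|y|)^{-2})$, so they belong to $L^2$. They are orthogonal to $Z_1,Z_2,Z_3$, by parity and because $\int\nabla Z_0\cdot\nabla U=\int Z_0U^5=0$.

\begin{prop}\label{propLin}
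For every $\tau>0$ there is $L\ge1$ with the following property. If $\phi$ solves \eqref{lin} and $\|\nabla\Pi\phi\|+\|\phi_s\|\le1$ on $[0,L]$, then
\[
\frac1L\int_0^L\Bigl(\int U^4(\Pi\phi)^2+\sum_{\Phi\in\mathcal T}\la\phi_s,\Phi\ra^2\Bigr)ds\le\tau .
\]
\end{prop}

\begin{proof}
The function $\gamma(s)=\la\phi,Y\ra=\la\Pi\phi,Y\ra$ is bounded on $[0,L]$ by an absolute constant and solves $\gamma''=\nu^2\gamma$. Hence $\int_0^L(\gamma^2+\gamma'^2)\le C$, and the solution $\gamma Y$ contributes $O(1/L)$ to the average. The numbers $\la\phi_s,Z_a\ra$, $a=1,2,3$, are constant in $s$. We remove them by subtracting a solution $s\,b\cdot\nabla U$ with $|b|\le C$, which does not change the integrand. It is thus enough to treat solutions with
\begin{equation}\label{inv}
\la\phi,Y\ra=\la\phi_s,Y\ra=\la\phi_s,Z_a\ra=0,\qquad a=1,2,3 .
\end{equation}

Let $H$ be the space of pairs $(\phi,\phi_s)\in\dot H^1\times L^2$ satisfying \eqref{inv}, modulo the stationary solutions $(Z_a,0)$, $a=0,\dots,3$. By \eqref{coer}, the conserved quantity defines a Hilbert norm on $H$ equivalent to $\|\nabla\Pi\phi\|+\|\phi_s\|$. So \eqref{lin} induces a strongly continuous unitary group $S(s)$ on the complexification of $H$.

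This group has no eigenvectors. Indeed, let $(\phi,g)$ be one, with eigenvalue $e^{i\sigma s}$. Then $\phi_s(s)=e^{i\sigma s}g$ is a distributional solution of \eqref{lin}, so $\cL g=\sigma^2g$ with $g\in L^2$. If $\sigma\ne0$, then $g=0$ by Kato's theorem. If $\sigma=0$, then $g$ is a combination of $Z_1,Z_2,Z_3$, since $Z_0\notin L^2$, and again $g=0$ by \eqref{inv}. In both cases $\cL\phi=0$, and the pair is zero in $H$.

The map $\mathcal K(\phi,g)=\bigl(U^2\Pi\phi,(\la g,\Phi\ra)_{\Phi\in\mathcal T}\bigr)$ is compact on $H$. The claim now follows from the RAGE theorem in the form
\[
\sup_{\|x\|_H\le1}\frac1L\int_0^L\|\mathcal KS(s)x\|^2ds\to0\quad\text{as }L\to\infty .
\]
We recall its proof. By finite rank approximation one may take $\mathcal Kx=(x,x_0)_H$. Let $A$ be the operator $x\mapsto\mathcal KS(\cdot)x$ from $H$ to $L^2([0,L],ds/L)$. Then $AA^*$ has kernel $(S(s-s')x_0,x_0)_H$. Its Hilbert--Schmidt norm tends to zero by Wiener's theorem, because the spectral measure of $x_0$ has no atoms.
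\end{proof}

\section{The nonlinear problem}\label{sNonlinear}

The errors in the reduced system will be bounded by
\[
\mathcal R=\frac1{|m|}\sum_j\Bigl(\int U_j^4w^2+(|\mu_j'|+|\xi_j'|)\sum_{\Phi\in\mathcal T}|\la u_t,\Phi_{[j]}\ra|\Bigr).
\]
The pointwise bound on $\mathcal R$ is just too weak for our purposes. We gain a small factor by integrating in time.

\begin{prop}\label{propAv}
Fix $\theta\in[0,\frac14)$, $C_0>0$ and $F=(P,v)$ as in \eqref{F}. Let $u$ be in the multi-bubble regime on an interval $I$ of length at most one. Assume that there are functions $\sigma_1(t),\sigma_2(t)$ such that $h=w-\sigma_1P$ and $\eta=u_t-\sigma_2F$ satisfy
\[
|\sigma_1|+|\sigma_2|\le C_0|m|,\qquad\|\nabla h\|+\|\eta\|\le C_0|m|^{1+\theta}\qquad\text{on }I .
\]
Then
\[
\int_I\mathcal R\,dt\le o(1)\sup_I|m|^{1+2\theta},
\]
where $o(1)\to0$ as $\sup_I\omega\to0$, uniformly in $u$ and $I$.
\end{prop}

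\begin{proof}
Let $\varrho=|m|^{1+\theta}$ and
\[
q_j^2=\int U_j^4h^2+\sum_{\Phi\in\mathcal T}\la u_t,\Phi_{[j]}\ra^2 .
\]
If $|\Phi|\le C(1+|y|)^{-2}$, then $|\Phi_{[j]}|\le C\mu_j^{1/2}(\mu_j+|x-\xi_j|)^{-2}$, and therefore
\begin{equation}\label{FPhi}
|\la F,\Phi_{[j]}\ra|\le C\mu_j^{1/2}|\log\mu_j|\le C|m|^{1/2}.
\end{equation}
Together with \eqref{mod}, this gives $q_j+|\mu_j'|+|\xi_j'|\le C\varrho$. Since $\int U_j^4(\sigma_1P)^2\le C|m|^4$, we get
\begin{equation}\label{Rq}
\mathcal R\le C|m|^\theta\sum_jq_j+C|m|^3 .
\end{equation}

Fix $j$ and $\tau>0$, and let $L$ be given by Proposition~\ref{propLin}. A \emph{window} is an interval $[t,t+L\mu_j(t)]\subset I$. On a window each $\mu_i$ changes by a factor $1+O(L\varrho)$, so $\varrho$ is constant up to a factor $1+o(1)$. We claim that, if $\sup_I\omega$ is small enough, then on every window
\begin{equation}\label{win}
\frac1{L\mu_j(t)}\int_t^{t+L\mu_j(t)}q_j^2\le C_1\tau\varrho(t)^2,
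\end{equation}
where $C_1$ does not depend on $\tau$.

Take any sequence of solutions and windows with $\omega\to0$. Let $\mu_n,\xi_n,\varrho_n$ be the values of $\mu_j,\xi_j,\varrho$ at the initial time $t_n$ of the window. For $s\in[0,L]$ set
\[
\phi_n(s,y)=\varrho_n^{-1}\bigl(\mu_n^{1/2}u(t_n+\mu_ns,\xi_n+\mu_ny)-\iota_jU(y)\bigr).
\]
Let $h_n$ and $\eta_n$ be the corresponding rescalings of $h/\varrho_n$ and $\eta/\varrho_n$, which preserve the norms of $\dot H^1$ and $L^2$ respectively. They are bounded in these spaces by $2C_0$. The other bubbles and $\sigma_1P$ have Lipschitz norm $O(|m|)$ in $B_j$. The function $\sigma_2F$ has $L^2$ norm $O(|m|^2R^{1/2})$ on any ball of radius $R\mu_n$. Since $|m|^2=o(\varrho)$, we have, uniformly in $s$,
\begin{align*}
\phi_n&=\iota_j\varrho_n^{-1}(U_{\hat\mu(s),\hat\xi(s)}-U)+h_n+o(1)&&\text{in }H^1_{loc},\\
\partial_s\phi_n&=\eta_n+o(1)&&\text{in }L^2_{loc},
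\end{align*}
with $|\hat\mu-1|+|\hat\xi|\le CL\varrho_n$. The first term of $\phi_n$ is bounded in $\dot H^1$, and its distance to the span of the $Z_a$ tends to zero.

By \eqref{W}, $\partial_s^2\phi_n+\cL\phi_n=O(\varrho_n)$ in $L^{6/5}_{loc}$. By the Arzel\`a--Ascoli theorem, along a subsequence $(\phi_n,\partial_s\phi_n)$ converges for every $s$, weakly in $H^1_{loc}\times L^2_{loc}$, to $(\phi,\phi_s)$, where $\phi$ is a solution of \eqref{lin} bounded in $\dot H^1\times L^2$.

By \eqref{orth} and \eqref{pair}, $\la h_n,\Theta_a\ra\to0$. Hence $h_n\rightharpoonup\Pi\phi$ in $\dot H^1$ and $\eta_n\rightharpoonup\phi_s$ in $L^2$, for every $s$. In particular $\|\nabla\Pi\phi\|+\|\phi_s\|\le2C_0$. Using \eqref{FPhi} once more, we find
\[
\varrho_n^{-2}q_j^2(t_n+\mu_ns)\to\int U^4(\Pi\phi)^2+\sum_{\Phi\in\mathcal T}\la\phi_s,\Phi\ra^2
\]
boundedly on $[0,L]$. By Proposition~\ref{propLin}, the limit of the averages is at most $4C_0^2\tau$. This proves \eqref{win} with $C_1=5C_0^2$.

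Finally, cover $I$ by consecutive windows and a leftover interval of length at most $L\sup_I\mu_j$. We obtain $\int_Iq_j\le(C\tau^{1/2}+o(1))\sup_I\varrho$. Since $\tau$ is arbitrary, \eqref{Rq} gives the result.
\end{proof}

\section{The reduced system}\label{sReduced}

The flow has two families of hyperbolic directions. The fast ones come from the negative eigenvalue of $\cL$, and are measured by
\[
b_j^\pm=\la u_t,Y_{[j]}\ra\pm\frac\nu{\mu_j}\la u-\iota_jU_j,Y_{[j]}\ra .
\]
The slow ones come from the functions $F_l$. These are singular, so we smooth each pole with the scaling mode of the corresponding bubble. Let
\[
\Gamma_j(x)=\frac1{2\pi\alpha_3\mu_j}Z_0\Bigl(\frac{x-\xi_j}{\mu_j}\Bigr),\qquad\tilde F_l=P_l+\sum_jv_j^l\,\Gamma_j .
\]
Then $-\Delta\Gamma_j=5U_j^4\Gamma_j$, $|\Gamma_j|\le CU_j/|m|$ and $\int U_j^5\Gamma_j=0$. Moreover $\|\Gamma_j-\Gamma(\cdot-\xi_j)\|=C\mu_j^{1/2}$, so that $\tilde F_l\in H^1$ and
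\begin{equation}\label{Ft}
\|\tilde F_l-F_l\|\le C\omega^{1/2}.
\end{equation}
We define
\[
X_l^\pm=\la u_t,\tilde F_l\ra\pm\kappa_l\la u,F_l\ra .
\]
By \eqref{L2} and \eqref{Ft},
\begin{equation}\label{Xapp}
X_l^\pm=\la u_t\pm\kappa_l(w,m),F_l\ra+O(d\omega^{1/2}).
\end{equation}

\begin{lemma}\label{lemODE}
In the multi-bubble regime,
\begin{align}
(b_j^\pm)'&=\pm\frac\nu{\mu_j}b_j^\pm+O\Bigl(\frac{d^2}{\mu_j}\Bigr).\label{fast}
\intertext{If in addition $d\le C|m|$, then}
(X_l^\pm)'&=\pm\kappa_lX_l^\pm+O(d\omega^{1/2}+\mathcal R).\label{slow}
\end{align}
\end{lemma}

\begin{proof}
Let $s_j=u-\iota_jU_j$. Then $\|s_j\|_{L^6(B_j)}\le Cd$ and
\begin{equation}\label{N}
u^5=\iota_jU_j^5+5U_j^4s_j+N_j,\qquad|N_j|\le C(U_j^3s_j^2+|s_j|^5).
\end{equation}
Since $\la Z_a,Y\ra=0$, we have $\la\partial_tU_j,Y_{[j]}\ra=0$. So \eqref{pair} and \eqref{mod} give
\[
\frac d{dt}\bigl(\mu_j^{-1}\la s_j,Y_{[j]}\ra\bigr)=\mu_j^{-1}\la u_t,Y_{[j]}\ra+O(d^2/\mu_j).
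\]
On the other hand,
\[
\frac d{dt}\la u_t,Y_{[j]}\ra=\frac{\nu^2}{\mu_j^2}\la s_j,Y_{[j]}\ra+\la N_j,Y_{[j]}\ra+\la u_t,\partial_tY_{[j]}\ra .
\]
The last two terms are $O(d^2/\mu_j)$, because $\|Y_{[j]}\|_{L^6}=C/\mu_j$ and $Y_{[j]}$ is exponentially small outside $B_j$. This proves \eqref{fast}.

To prove \eqref{slow}, note first that
\[
\frac d{dt}\la u,F_l\ra=\la u_t,F_l\ra=\la u_t,\tilde F_l\ra+O(d\omega^{1/2}).
\]
It is therefore enough to show that
\begin{equation}\label{goal}
\frac d{dt}\la u_t,\tilde F_l\ra=\kappa_l^2\la u,F_l\ra+O(d\omega+\mathcal R).
\end{equation}
By \eqref{W} and \eqref{P}, the left-hand side equals
\[
\kappa_l^2\la u,F_l\ra+\la u_t,\partial_t\tilde F_l\ra+\int\Bigl(u^5\tilde F_l-5u\sum_jv_j^lU_j^4\Gamma_j\Bigr).
\]
The second term is $O(\mathcal R)$, because
\[
\partial_t\Gamma_j=-\frac1{2\pi\alpha_3\mu_j^{1/2}}\bigl(\mu_j'(Z_0+y\cdot\nabla Z_0)_{[j]}+\xi_j'\cdot(\nabla Z_0)_{[j]}\bigr).
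\]
In the integral, the contribution of $u^5\tilde F_l$ outside all the balls, and that of $uU_j^4\Gamma_j$ outside $B_j$, are $O(d^4)$. What is left is the sum over $j$ of
\begin{equation}\label{two}
\int_{B_j}u^5\Bigl(P_l+\sum_{i\ne j}v_i^l\Gamma_i\Bigr)+v_j^l\int_{B_j}(u^5-5U_j^4u)\Gamma_j .
\end{equation}

The condition $M_{\kappa_l}v^l=0$ enters here. By \eqref{P},
\[
P_l(\zeta_j)+\sum_{i\ne j}v_i^l\Gamma(\zeta_j-\zeta_i)=0 .
\]
So the bracket in the first integral of \eqref{two} is $O(|x-\xi_j|+\omega)$. Since $|u|^5\le C(U_j^5+|s_j|^5)$, that integral is $O(d\omega)$.

For the second integral, \eqref{N} gives $u^5-5U_j^4u=-4\iota_jU_j^5+N_j$. We have $\int_{B_j}U_j^5\Gamma_j=O(d^5)$. Since $s_j=w+O(|m|)$ in $B_j$,
\[
\int_{B_j}|N_j\Gamma_j|\le\frac C{|m|}\Bigl(\int U_j^4w^2+|m|^2\mu_j+d^5\Bigr)\le C(\mathcal R+d^3).
\]
This proves \eqref{goal}.
\end{proof}

\section{Concentrating multi-bubble}\label{sProof}

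We recall the local theory for \eqref{W}, see \cite{KM}. There is $\delta_0>0$ such that, if the free evolution of the data has norm at most $\delta_0$ in $L^5(I;L^{10})$, then the solution exists on $I$, has norm at most $2\delta_0$ in that space, and depends continuously on the data. By the Strichartz estimate, this has the following consequence.
\begin{itemize}
\item[(C)] There is $\delta_1>0$ such that, for each compact set of $\dot H^1\times L^2$, all data within distance $\delta_1$ of it have a common time of existence and a common $L^5L^{10}$ bound.
\end{itemize}

Let $\kappa$ and $v$ be as in Theorem~\ref{thm1}, and let $F=(P,v)$ be given by \eqref{F}. Fix $\theta\in(0,\frac14)$ such that $(1+2\theta)\kappa$ is not one of the $\kappa_l$. Set
\[
\ep(t)=e^{-\kappa t},\qquad\varrho=\ep^{1+\theta},\qquad\mathcal U=\{l:\kappa_l>(1+2\theta)\kappa\}.
\]
We measure the distance to the linear mode $\ep F$ by
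\[
f=(h,n)=(w-\ep P,\,m-\ep v),\qquad\eta=u_t+\kappa\ep F,\qquad D=\|\nabla h\|+|n|+\|\eta\| .
\]

\begin{prop}\label{propT}
There is $T_0$ such that, for every $T>T_0$, equation \eqref{W} has a solution in the multi-bubble regime on $[T_0,T]$ with $D\le\varrho$ and $|\xi-\zeta|\le C\ep$. The constant $C$ does not depend on $T$.
\end{prop}

\begin{proof}
In this proof, $o(\cdot)$ refers to the limit $T_0\to\infty$, uniformly in all other variables.

\emph{Step 1. Final data.} Let $\tilde\mu_j=(\ep(T)v_j/4\pi\alpha_3)^2$ and $\tilde Y_j=\tilde\mu_j^{-3/2}Y((\cdot-\zeta_j)/\tilde\mu_j)$. Let $\beta=((\beta_j)_{j\le k},(\beta_l')_{l\in\mathcal U})$ range over the closed ball $\mathcal B$ of radius $\ep(T)^{1+2\theta}$. We solve \eqref{W} backwards from
\[
u(T)=\sum_j\iota_jU_{\tilde\mu_j,\zeta_j}+\ep(T)P,\qquad u_t(T)=-\kappa\ep(T)F+\sum_j\beta_j\tilde Y_j+\sum_{l\in\mathcal U}\beta_l'F_l .
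\]
By \eqref{pair} and \eqref{near}, at time $T$ the parameters differ from $(\tilde\mu_j,\zeta_j)$ by $O(\ep^2\tilde\mu_j)$. Hence, at time $T$,
\begin{equation}\label{dataT}
\|\nabla h\|+|n|+\|u-\ep F\|\le C\ep^2,\qquad\|\eta\|\le C\ep^{1+2\theta}.
\end{equation}

Let $[t_*,T]\subset[T_0,T]$ be the largest interval on which the solution is in the multi-bubble regime and $D\le2\varrho$. There $d$ and all $|m_j|$ are comparable to $\ep$. Integrating \eqref{mod} gives $|\xi-\zeta|\le C\ep$, and so $\omega\le C\ep$. By (C), the solution and its decomposition extend slightly beyond $t_*$. Thus either $t_*=T_0$ or $D(t_*)=2\varrho(t_*)$.

\emph{Step 2. Equations for the modes.} Let
\[
\hat X_l^\pm=X_l^\pm+(\kappa\mp\kappa_l)\ep\la F,F_l\ra .
\]
Since $\la F,F_l\ra=0$ unless $\kappa_l=\kappa$, the added term solves $X'=\pm\kappa_lX$. We apply Lemma~\ref{lemODE}, and Proposition~\ref{propAv} with $\sigma_1=\ep$ and $\sigma_2=-\kappa\ep$. As $1+2\theta<\frac32$, we obtain on $[t_*,T]$
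\begin{align}
(b_j^\pm)'&=\pm\frac\nu{\mu_j}b_j^\pm+r_j^\pm,&|r_j^\pm|&\le C\ep^2/\mu_j,\label{eb}\\
(\hat X_l^\pm)'&=\pm\kappa_l\hat X_l^\pm+R_l^\pm,&\int_t^{\min(t+1,T)}|R_l^\pm|&=o(\ep(t)^{1+2\theta}).\label{eX}
\end{align}
By \eqref{Xapp},
\begin{equation}\label{Xf}
\hat X_l^\pm=\la\eta\pm\kappa_lf,F_l\ra+O(\ep^{3/2}).
\end{equation}
Set $\beta'_l=0$ for $l\notin\mathcal U$. From \eqref{dataT}, \eqref{Xf}, \eqref{pair} and \eqref{FPhi} we get
\begin{equation}\label{modesT}
b_j^\pm(T)=\beta_j+o(\ep(T)^{1+2\theta}),\qquad\hat X_l^\pm(T)=\beta_l'+o(\ep(T)^{1+2\theta}).
\end{equation}

\emph{Step 3. Choice of $\beta$.} The modes $b_j^-$, and $\hat X_l^-$ with $l\in\mathcal U$, grow too fast backwards in time. Let $X$ denote any of them, and write its equation as $X'=-\lambda X+R$, with $\lambda=\nu/\mu_j$ or $\lambda=\kappa_l$. For $t\in[t_*,T]$ define
\[
\mathcal N(t)=\max_{[t,T]}\frac D\varrho,\qquad\chi(t)=\min\{1,2-\mathcal N(t)\},
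\]
and
\[
\mathcal I_X(t)=\int_{t_*}^te^{-\int_s^t\lambda}\chi(s)R(s)\,ds .
\]
We claim that
\begin{equation}\label{I}
\mathcal I_X(t)=o(\ep(t)^{1+2\theta}).
\end{equation}
For $X=\hat X_l^-$, we sum \eqref{eX} over unit intervals and use $\kappa_l>(1+2\theta)\kappa$. For $X=b_j^-$ we have $\lambda\ge4\kappa$, so $\ep(s)^2\le\ep(t)^2e^{\frac12\int_s^t\lambda}$. Then \eqref{eb} gives $|\mathcal I_X(t)|\le C\ep(t)^2$.

Consider the map
\[
\beta\mapsto\beta-\bigl(X(T)-\mathcal I_X(T)\bigr)_X ,
\]
where the components of $\beta$ are matched with the modes as in \eqref{modesT}. By \eqref{modesT} and \eqref{I}, it sends $\mathcal B$ into itself.

It is also continuous. To see this, extend $\chi$ by zero to $[T_0,t_*)$, and fix $\beta_0\in\mathcal B$ and $s\in[T_0,T]$. If $\chi(s)>0$ for $\beta_0$, continuous dependence applies on $[s,T]$. The quantities $\chi$, $\lambda$ and $R$ are then continuous at $\beta_0$, since the formulas in the proof of Lemma~\ref{lemODE} depend continuously on $(u,u_t)$. If $\chi(s)=0$ for $\beta_0$, then $D=2\varrho$ at some time in $[\max(s,t_*),T]$, and so $\chi(s)\to0$ as $\beta\to\beta_0$. For fixed $T$ the integrands are bounded, and dominated convergence applies.

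By Brouwer's theorem there is $\beta$ such that $X(T)=\mathcal I_X(T)$ for all these modes. We fix it. Let $[t_1,T]\subset[t_*,T]$ be the interval on which $\mathcal N\le1$. There $\chi=1$, so $X$ and $\mathcal I_X$ solve the same linear equation and $X=\mathcal I_X$ on $[t_1,T]$. We shall prove that
\begin{equation}\label{improve}
D=o(\varrho)\quad\text{on }[t_1,T].
\end{equation}
For $T_0$ large this forces $t_1=T_0$, which proves the proposition.

\emph{Step 4. The remaining modes.} We integrate \eqref{eb} and \eqref{eX} backwards from $T$, using \eqref{modesT}. The modes $b_j^+$ and $\hat X_l^+$ are damped in this direction. The modes $\hat X_l^-$ with $l\notin\mathcal U$ grow at the rate $\kappa_l<(1+2\theta)\kappa$. Together with \eqref{I}, this gives on $[t_1,T]$
\[
|b_j^\pm|+|\hat X_l^\pm|\le C\ep^{1+2\theta}\quad\text{for all }j,l,\qquad\hat X_l^+=o(\ep^{1+2\theta})\quad\text{for }l\notin\mathcal U .
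\]
Now $F$ is a combination of the $F_l$ with $\kappa_l=\kappa$. Hence, by \eqref{Xf}, \eqref{pair} and \eqref{orth},
\begin{gather}
\la\eta+\kappa f,F\ra=o(\ep^{1+2\theta}),\label{key}\\
\la f,F_l\ra=o(\varrho),\qquad\mu_j^{-1}\la h,\Phi_{[j]}\ra=o(\varrho)\quad\text{for }\Phi\in\{Y,\Theta_0,\dots,\Theta_3\}.\label{almost}
\end{gather}

\emph{Step 5. Conservation of energy.} We insert $(w,m)=\ep F+f$ and $u_t=-\kappa\ep F+\eta$ in Lemma~\ref{lemE}. By Lemma~\ref{lemQ}, the terms of order $\ep^2$ cancel. Also $\int U_j^4(\ep^2P^2+\ep|Ph|)=O(\ep^3)$. We find
\[
2\bigl(E-kJ(U)\bigr)=\|\eta\|^2+Q_{\mu,\xi}(f)-2\kappa\ep\la\eta+\kappa f,F\ra+O(\ep^3).
\]
By \eqref{key}, the last two terms are $o(\varrho^2)$. Evaluating at $T$ and using \eqref{dataT}, we see that the constant on the left is $o(\varrho(T)^2)$. Therefore
\begin{equation}\label{small}
\|\eta\|^2+Q_{\mu,\xi}(f)=o(\varrho^2)\quad\text{on }[t_1,T].
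\end{equation}

Take any sequence $T_0\to\infty$, with corresponding solutions and times $t\in[t_1,T]$. Pass to a subsequence on which $f/\varrho\rightharpoonup f_\infty$ in $\mathcal X$. By \eqref{almost} and Lemma~\ref{lemQ}, $Q(f_\infty)\ge0$. Then \eqref{almost}, Lemma~\ref{lemC} and \eqref{small} show that $\eta/\varrho\to0$ in $L^2$ and that $f/\varrho\to f_\infty$ strongly in $\mathcal X$.

As the sequence was arbitrary, $\|\eta\|=o(\varrho)$ uniformly on $[t_1,T]$. Since $\partial_t(u-\ep F)=\eta$, integration from $T$ and \eqref{dataT} give $\|u-\ep F\|=o(\varrho)$. By \eqref{L2}, $f=o(\varrho)$ in $L^2$. Hence every limit $f_\infty$ is zero, and \eqref{improve} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $u_n$ be the solutions given by Proposition~\ref{propT} for a sequence $T=T_n\to\infty$, with $T_0$ large. On each bounded time interval, their parameters stay in a compact set and are uniformly Lipschitz, by \eqref{mod}. By (C), the $u_n$ are bounded in $L^5L^{10}$ on that interval.

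Along a subsequence, the parameters converge locally uniformly and $(u_n,\partial_tu_n)(t)\rightharpoonup(u,u_t)(t)$ in $\dot H^1\times L^2$ for every $t\ge T_0$. By Rellich's theorem, $u$ satisfies \eqref{W} in the sense of distributions. Since $u^5\in L^1_{loc}([T_0,\infty);L^2)$, Duhamel's formula shows that $u$ is a solution in the class considered.

The bounds $D\le\varrho$ and $|\xi-\zeta|\le C\ep$ pass to the weak limit, and they give all the stated estimates. Letting $t\to\infty$ in the conserved energy gives $E=kJ(U)$.
\end{proof}

\section{Necessity of the condition}\label{sNec}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By \eqref{near} we may assume that \eqref{orth} holds for large $t$, since this changes each $\mu_j$ by a factor $1+o(1)$. Then $u$ is in the multi-bubble regime, $\omega\to0$ as $t\to\infty$, and $E=kJ(U)$. Lemma~\ref{lemE} gives
\begin{equation}\label{zero}
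\|u_t\|^2+Q_{\mu,\xi}(w,m)=o(d^2).
\end{equation}

\emph{Step 1. The fast modes are negligible.} Let $\mathcal B_\pm=\sum_j(b_j^\pm)^2$. We first note that
\begin{equation}\label{dB}
d^2\le C(|m|^2+\mathcal B_++\mathcal B_-).
\end{equation}
Otherwise $|m|$ and all $b_j^\pm$ are $o(d)$ along a sequence of times. Lemma~\ref{lemC} then applies to $(w,m)/d$, whose weak limit has the form $(h_\infty,0)$. With \eqref{zero} this gives $d=o(d)$, which is impossible.

By \eqref{fast} and \eqref{mod},
\[
\pm\mathcal B_\pm'\ge\frac{c\mathcal B_\pm-Cd^3}{|m|^2},\qquad|(|m|^2)'|\le Cd\le\frac{Cd^3}{|m|^2}.
\]
Fix $\tau\in(0,1)$. At a large time where $\mathcal B_+\ge\tau(|m|^2+\mathcal B_-)$, \eqref{dB} gives $d^3=o(\mathcal B_+)$. Hence both $\mathcal B_+$ and $\mathcal B_+-\tau(|m|^2+\mathcal B_-)$ have positive derivative. The inequality then persists and $\mathcal B_+$ keeps increasing, which contradicts $\mathcal B_+\to0$. Thus $\mathcal B_+=o(|m|^2+\mathcal B_-)$.

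Next, at a large time where $\mathcal B_-\ge\tau|m|^2$, we have $d^3=o(\mathcal B_-)$, and so
\[
\Bigl(\log\frac{\mathcal B_-}{|m|^2}\Bigr)'\le\frac{-c+o(1)}{|m|^2}\le-1 .
\]
Hence $\mathcal B_-\le\tau|m|^2$ for all large $t$. We conclude that $b_j^\pm=o(|m|)$ and $d\le C|m|$.

\emph{Step 2. The slow modes control the solution.} Let $X\in\R^{2p}$ be the vector of all the $X_l^\pm$, so that $|X|\le C|m|$. Consider a sequence of times tending to infinity along which
\[
\frac{(w,m)}{|m|}\rightharpoonup f=(h,n),\qquad\frac{u_t}{|m|}\rightharpoonup g,\qquad\frac{X_l^\pm}{|m|}\to x_l^\pm .
\]
Then $|n|=1$ and, by \eqref{Xapp}, $x_l^\pm=\la g\pm\kappa_lf,F_l\ra$. By Step 1, Lemma~\ref{lemC} and \eqref{zero}, we have $\|g\|^2+Q(f)\le0$. Write $f^\perp=f-\sum_l\la f,F_l\ra F_l$. Lemma~\ref{lemQ} and Bessel's inequality give
\[
0\le Q(f^\perp)\le-\sum_lx_l^+x_l^- .
\]
Since $\det M_0\ne0$, the last assertion of Lemma~\ref{lemQ} shows that
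\begin{equation}\label{limit}
\text{if all }x_l^+=0,\text{ then }f=-\sum_l\frac{x_l^-}{2\kappa_l}F_l .
\end{equation}
In particular the $x_l^\pm$ cannot all vanish, because $f\ne0$. So $|X|$ is comparable to $|m|$ for large $t$.

\emph{Step 3. The exponent.} Let $A$ be the diagonal matrix with entries $\pm\kappa_l$. We use \eqref{slow}, and Proposition~\ref{propAv} with $\theta=\sigma_1=\sigma_2=0$. They give $X'=AX+R$ with $\int_t^{t+1}|R|=o(\sup_{[t,t+1]}|X|)$. Hence
\begin{equation}\label{step}
X(t+s)=e^{sA}X(t)+o(|X(t)|)\quad\text{uniformly for }s\in[0,1].
\end{equation}

We finish with the classical argument of Poincar\'e and Perron. Cut the spectrum of $A$ between two consecutive eigenvalues. Let $r_i\in[0,\infty]$ be the quotient of the norms of the upper and lower parts of $X(i)$, for integer $i$. Given $0<\tau<\tau'$, \eqref{step} shows that for large $i$
\[
r_i\ge\tau\quad\Longrightarrow\quad r_{i+1}\ge\min\{(1+c)r_i,\tau'\},
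\]
with $c>0$ depending only on $A$. So either $r_i\to0$ or $r_i\to\infty$.

Applying this to every cut, we find an eigenvalue of $A$ whose eigenspace is approached by $X(t)/|X(t)|$. By \eqref{step}, $t^{-1}\log|X(t)|$ converges to this eigenvalue. Since $X\to0$ and $A$ is invertible, the eigenvalue is $-\kappa$, where $\kappa$ is one of the $\kappa_l$. As $\mu_j$ is comparable to $|X|^2$, we get $t^{-1}\log\mu_j\to-2\kappa$.

For any limit as in Step 2, we now have $x_l^+=0$ for all $l$, and $x_l^-=0$ unless $\kappa_l=\kappa$. By \eqref{limit}, $n\in\ker M_\kappa$. Finally $\iota_jn_j\ge c_0>0$, so we can take $v=n$.
\end{proof}

\section{The case of positive bubbles, and a rectangle}\label{sEx}

\begin{proof}[Proof of Corollary~\ref{cor}]
The matrix $M_0$ is symmetric, nonzero and has zero trace. So its least eigenvalue is negative. The least eigenvalue of $M_\kappa$ is strictly increasing and positive for large $\kappa$, hence it vanishes exactly once, at $\kappa=\kappa_1$. The off-diagonal entries of $M_{\kappa_1}$ are negative. As in \cite{BLR,MS}, the Perron--Frobenius theorem shows that its kernel is spanned by a vector with positive components. Theorem~\ref{thm1} applies to this vector.
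\end{proof}

For every $\kappa$, the least eigenvalue of $M_\kappa$ has a positive eigenvector, and no positive vector is orthogonal to it. So a positive null vector exists only for $\kappa=\kappa_1$. Under the assumptions of Theorem~\ref{thm2}, this is the only possible exponent for positive bubbles.

For two points at distance $R$, the matrix $4\pi M_\kappa$ has the eigenvalues $\kappa\mp e^{-\kappa R}/R$, with eigenvectors $(1,\pm1)$. In particular $\det M_0\ne0$. Only the first eigenvalue can vanish, and it does so when
\[
\kappa Re^{\kappa R}=1,\qquad\text{that is,}\qquad\kappa=\frac{0.567\ldots}{R}.
\]
Theorems~\ref{thm1} and \ref{thm2} show that a pure two-bubble with comparable scales exists if and only if the two signs agree, and that it has this exponent.

Finally, take the vertices of a rectangle with sides $r$ and $R\ge2r$, and diagonal $\ell$. Let $v$ be equal to $1$ at the ends of one short side and to $-1$ at the ends of the other. Then
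\[
4\pi M_\kappa v=\Bigl(\kappa-\frac{e^{-\kappa r}}r+\frac{e^{-\kappa R}}R+\frac{e^{-\kappa\ell}}\ell\Bigr)v .
\]
The bracket is negative at $\kappa=0$ and positive for large $\kappa$. Theorem~\ref{thm1} therefore gives a pure four-bubble with two positive and two negative bubbles. Its exponent is smaller than that of the positive solution which Corollary~\ref{cor} places at the same points.

\end{document}
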